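# Crepant Resolution of Three-Dimensional Quotient Singularities in Every Characteristic

Claude

*Autonomous unpublished manuscript*

## §1. Introduction

This paper decides which quotients of $\mathbb A^3$ by finite linear groups have a crepant resolution, over an algebraically closed field $k$ of any characteristic $p\ge 0$. For subgroups of $SL(3,k)$ it also computes the Euler number of the resolution.

The question comes from the orbifold Euler number of string theory, which led to the following statement.

**Conjecture.** *For a finite group $G\subset SL(3,\mathbb C)$, the quotient $\mathbb C^3/G$ has a crepant resolution whose Euler number counts the conjugacy classes of $G$.*

Ito [13] proved it for trihedral groups, which are generated by diagonal matrices and a cyclic permutation of the coordinates. The proof for all groups was completed by Ito [14], Markushevich [19] and Roan [22]. Bridgeland, King and Reid [5] gave a uniform construction, and Batyrev [2] proved the Euler number formula in all dimensions.

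The statement changes when $p$ divides $|G|$. Yasuda [28] treated groups of order $p$; see also Fan and Li [9]. For $p=3$, Yamamoto resolved the quotients by monomial subgroups of $SL(3,k)$ ([27], see also Fan [8]) and found quotients that are not log canonical [26]. This work centres on groups without reflections. When $p$ divides $|G|$, reflections cannot simply be divided out: the quotient may be singular, and the remaining action need not be linear. For $p=2$, every subgroup of $GL(3,k)$ of even order contains a reflection.

Here no condition is placed on the group or on the characteristic. Put $V=\mathbb A^3_k$ and $X=V/G$, and let $o\in X$ be the image of the origin.

**Definition.** A *reflection* is an element $g\neq1$ that fixes a plane, its *mirror*, pointwise. It is a *transvection* if it is unipotent, and a *homology* otherwise. The subgroup of $G$ generated by reflections is denoted by $R$.

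**Definition.** If the invariants of a group form a polynomial ring, the *degrees* of the group are the degrees of its homogeneous generators.

**Definition.** A *crepant resolution* is a proper birational morphism $f:\widetilde X\to X$ from a smooth variety with $K_{\widetilde X}=f^*K_X$. We write $\chi$ for the $\ell$-adic Euler number.

**Theorem 1.1 (Main Theorem).** *Let $G\subset GL(3,k)$ be a finite group.*

**(A)** *The following are equivalent.*

1. *$X$ has a projective crepant resolution.*
2. *$X$ has a crepant resolution.*
3. *$K_X$ is Cartier and $X$ is canonical.*
4. *$K_X$ is Cartier and $X\setminus\{o\}$ is canonical.*

**(B)** *Suppose $G\subset SL(3,k)$. Let $P$ be a Sylow $p$-subgroup (trivial if $p=0$), let $P_0\subset P$ be generated by the reflections in $P$, and let $\kappa$ be the number of conjugacy classes of $G/R$. Then $X$ has a crepant resolution if and only if $K_X$ is Cartier and $P$ occurs in this table.*

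| Type | Sylow subgroup | $\chi(\widetilde X)$ |
|---|---|---|
| (I) | $P=P_0$ | $\kappa$ |
| (II) | $p=3$, $P$ of order $3$, $P_0=1$ | $\kappa+3$ if a generator of $P$ is conjugate to its inverse, and $\kappa$ otherwise |
| (III) | $p=2$, $[P:P_0]=2$, $P_0$ has degrees $1,1,q$ | $(q+2)\kappa/4$ |
| (IV) | $p=2$, $[P:P_0]=2$, $P_0$ has degrees $1,2,4$ | $5$ |

All four types occur. The Conjecture, and with it the trihedral theorem, is the case $k=\mathbb C$ of type (I). For groups outside $SL(3,k)$ we prove the existence criterion (A) but give no table. Part (A) fails in dimension four and for finite group schemes (Remark 5.4).

The main device is translation along a vector fixed by the group, which reduces the problem to a surface singularity over an imperfect field. It is set up in §2. In §3 we find normal subgroups with polynomial invariants. We construct the resolutions and prove (A) in §4, and prove (B) in §5.

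## §2. Some properties of quotient singularities in characteristic $p$

Call $X$ *resolvable* if it has a projective crepant resolution. Since $X$ is a cone, $K_X$ is trivial whenever it is Cartier. We use three standard facts.

**(F1)** For $v\in V$ with stabilizer $G_v$, the map $V/G_v\to X$ is étale at the image of $v$. Let $N$ be normal in $G$. An element of $G\setminus N$ that fixes a divisor of $V/N$ pointwise is congruent to a reflection modulo $N$. So $V/N\to X$ is étale in codimension one if $R\subset N$. If $R=1$, then $K_X$ is Cartier exactly when $G\subset SL(3,k)$.

**(F2)** A homogeneous system of parameters of $k[V]^G$ whose degrees have product $|G|$ generates $k[V]^G$ [7].

**(F3)** A variety with a $\mathbb G_m$-action has the Euler number of its fixed locus. All crepant resolutions of $X$ have the same Euler number, because each computes the stringy motive of $X$ [28].

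**Theorem 2.1.** *Let a finite group $\Gamma$ of order invertible in $k$ act faithfully on a smooth quasi-projective threefold $Y$, preserving a nowhere vanishing $3$-form. Then $\Gamma\text{-Hilb}(Y)\to Y/\Gamma$ is a projective crepant resolution. If $Y=V$ with a linear action, its Euler number is the number of conjugacy classes of $\Gamma$.*

The first assertion is [5, Theorem 1.2]. It is written there over $\mathbb C$, but the proof needs only that $|\Gamma|$ be invertible. For the second see [2], and [23], [29] in positive characteristic.

**Corollary 2.2.** *Suppose $K_X$ is Cartier, and let $N$ be a normal subgroup whose index is invertible in $k$.*

1. *If $k[V]^N$ is polynomial, then $X$ is resolvable. If moreover $N=R$, then $\chi(\widetilde X)=\kappa$.*
2. *If $R\subset N$ and $V/N$ has a $G/N$-equivariant projective crepant resolution, then $X$ is resolvable.*
3. *If $R\subset N$ and $X$ is canonical, then $V/N$ is canonical.*

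**Proof.** (1) By Maschke's theorem, $G/N$ acts linearly on suitable generators. Divide by its reflections, using the Chevalley–Shephard–Todd theorem, and linearize again. Then apply (F1) and Theorem 2.1.

(2) A generator of $\omega_X$ pulls back to an invariant nowhere vanishing form on the resolution, so Theorem 2.1 applies.

(3) The covering $V/N\to X$ is tame and étale in codimension one. It therefore multiplies log discrepancies by ramification indices. ∎

**Proposition 2.3.** *If $X$ has a crepant resolution, then $K_X$ is Cartier and $X$ is canonical.*

**Proof.** Only the first assertion needs proof. We have $\mathrm{Cl}(X)=\mathrm{Hom}(G/R,k^*)$ [3, §3.9]. So the index one cover of $X$ is $V/G'$, with $G/G'$ cyclic of order invertible in $k$. By crepancy, the normalization $X'$ of $\widetilde X$ in this cover is étale over $\widetilde X$. Hence $G/G'$ acts freely on $X'$.

Let $g\in G$ be semisimple. In eigencoordinates of $g$, take a monomial valuation with positive, rationally independent weights. It is fixed by $g$ and has residue field $k$. Its centre on $X'$ is a closed point fixed by $g$, so $g\in G'$. Thus $G'=G$. ∎

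**Proposition 2.4.** *Let a finite group $H\subset GL(3,k)$ fix a line $L$ pointwise, and let $l$ be the image of $L$ in $Z=V/H$. Suppose that, at the generic point $\eta$ of $l$, $Z$ is canonical and $K_Z$ is Cartier. Then repeatedly blowing up the reduced singular locus gives a crepant resolution $Y\to Z$. If it has $r$ exceptional divisors, then $\chi(Y)=1+r$.*

**Proof.** Translations along $L$ commute with $H$. So $\mathbb G_a$ acts on $Z$ and on each blow-up, and it acts simply transitively on the points of $l$. The singular locus of $Z$ has dimension at most one and is stable under $\mathbb G_a$ and $\mathbb G_m$. Hence it lies in $l$.

The two-dimensional ring $\mathcal O_{Z,\eta}$ is regular or a rational double point. Blowing up singular points leads to its minimal resolution, which is crepant. This holds for any residue field ([18, §§4, 8], [16, §2.2]).

Every nonempty closed $\mathbb G_a$-stable set lying over $l$ dominates $l$. Therefore $K_Z$ is Cartier everywhere, the last blow-up $Y$ is smooth, and every exceptional divisor is seen over $\eta$. So $Y\to Z$ is crepant.

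For the same reason the first direct image of $\mathcal O_Y$ vanishes. The reduced fibre over $o$ is thus a tree of projective lines, one for each exceptional divisor. It contains all $\mathbb G_m$-fixed points, so $\chi(Y)=1+r$. ∎

The normalizer of $H$ acts on this resolution. By (F1), condition (4) of Theorem 1.1 allows us to apply the proposition to $G_v$ for every $v\ne0$.

## §3. Normal subgroups with polynomial invariants

From now on $p>0$, and $P$ is a Sylow $p$-subgroup of $G$. Let $S$ be the subgroup generated by all $p$-elements of $G$. It is normal, of index prime to $p$.

Reducible transvection groups were studied by Nakajima [21], Stepanov [25], and Shchigolev and Stepanov [24]. The polynomiality statements below overlap with their work. We give proofs because we also need the residual action. Part (3) of the first lemma goes back to Landweber and Stong [17].

**Lemma 3.1.** *Let $E\subset k$ be an additive subgroup of order $n$, acting on $k[y]$ by translation.*

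1. *A cocycle of $E$ with values in the polynomials of degree $<mn$ is the coboundary of such a polynomial.*
2. *A homomorphism $E\to k$ is the coboundary of an additive polynomial of degree $\le n/p$.*
3. *A finite group of maps $(x,y,z)\mapsto(x,y+ax,z+cx)$ has invariant ring $k[x,u_1,u_2]$. Each $u_i$ is homogeneous of $p$-power degree and additive in $(y,z)$.*

**Proof.** (1) Put $u=\prod_{a\in E}(y+a)$. The module is $\bigoplus_{i<m}u^i\,k[y]_{<n}$, and evaluation on $E$ identifies $k[y]_{<n}$ with the regular representation.

(2) These additive polynomials inject into $\mathrm{Hom}(E,k)$, and the dimensions agree.

(3) Adjoin one translation at a time. It adds $\lambda_ix^{d_i}$ to $u_i$, where $d_1\le d_2$ are the degrees. After subtracting a multiple of $u_1^{d_2/d_1}$ from $u_2$, only one $\lambda_i$ is nonzero. Replace that $u_i$ by $u_i^p-(\lambda_ix^{d_i})^{p-1}u_i$. ∎

Choose coordinates in which the elements of $P$ act by
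$$x\mapsto x,\qquad y\mapsto y+ax,\qquad z\mapsto z+by+cx .$$
The maps $a,b:P\to k$ are homomorphisms; call their kernels $P_a$ and $P_b$. The reflections are the nontrivial elements of $P_a\cup P_b$, so $P_0=P_aP_b$. If $b$ vanishes identically, then $P=P_0$ and Lemma 3.1(3) applies.

**Proposition 3.2.** *Suppose $b$ does not vanish identically. Then $k[V]^{P_0}=k[x,Y,Z]$, with degrees $1,d,dq$, where $d$ and $q$ are powers of $p$. Put $\xi=x^d$. The group $E=P/P_0$ acts by*
$$Y\mapsto Y+\alpha_g\xi,\qquad Z\mapsto Z+\varphi_g(\xi,Y).$$
*Here $\alpha:E\to k$ is an injective homomorphism, and $\varphi_g$ is a form of degree $q$ in which $Y^q$ occurs for every $g\ne1$.*

**Proof.** Put $d=|a(P_b)|$ and $Y=\prod_{a\in a(P_b)}(y+ax)$. The commutators of $P_b$ with one element having $b\ne0$ give $d$ distinct elements of $P_a$. Hence $|P_a|=dq$ for a power $q$ of $p$.

The polynomial $\Pi(t)=\prod_{P_a}(t+by+cx)$ is additive in $t$ and has $P$-invariant coefficients. Put $Z_0=\Pi(z)$, so that $k[V]^{P_a}=k[x,y,Z_0]$. For $g\in P$ we have $gZ_0-Z_0=\Pi(by+cx)$. The monomial $y^{dq}$ occurs here exactly when $b(g)\notin b(P_a)$, that is, when $g\notin P_0$.

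Set $x=1$ and apply Lemma 3.1(1) to $P_0/P_a$. This gives a form $h_0(x,y)$ of degree $dq$, divisible by $x$, such that $Z=Z_0-h_0$ is $P_0$-invariant. By (F2), $x,Y,Z$ generate $k[V]^{P_0}$. Finally, $gZ-Z$ lies in $k[x,y]^{P_0}=k[x,Y]$, which gives the stated action. ∎

**Proposition 3.3.** *Suppose the $G$-module $V$ has a composition factor $W$ of dimension two. Then $k[V]^S$ is polynomial and $P=P_0$.*

**Proof.** The group $S$ acts trivially on the other factor. Let $\bar S$ be its image in $SL(W)$, and $N$ the kernel. The group $\bar S$ is trivial or irreducible, and it is generated by transvections.

By Dickson's classification, a nontrivial $\bar S$ is $SL(2,q)$ for a power $q$ of $p$, or $SL(2,5)$ with $p=3$, or dihedral of twice odd order with $p=2$. All these have polynomial invariants on the plane [21], [15].

Consider extensions between the natural module of $\bar S$ and the trivial module. They split for odd $p$, since $-1\in\bar S$. They split in the dihedral case, since the natural module is projective. For $SL(2,q)$ with $q=2^s\ge4$, the extension group is one-dimensional [6].

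*Case 1: $W=\{x=0\}$ is a submodule.* Write $k[V]^N=k[x,u_1,u_2]$ as in Lemma 3.1(3). If $\deg u_1<\deg u_2$, then $u_1|_W$ is a power of a linear form spanning a $G$-stable line. This is impossible, so both have the same degree $\delta$. Put $\xi=x^\delta$. The invariants of degree $\delta$ form an $\bar S$-module $M=\langle\xi,u_1,u_2\rangle$.

If $M$ splits, then $V/S=\mathbb A^1\times\mathbb A^2/\bar S$ is an affine space. Otherwise $\bar S=SL(2,q)$ with $q=2^s\ge4$, and we may take $u_1,\xi,u_2$ to be the coefficients of a binary quadratic form. For $\xi=1$ put
$$f_1=u_1u_2^q+u_1^qu_2+\sum_{i=0}^{s-1}(u_1u_2)^{2^i},\qquad f_2=\prod_{\lambda\in\mathbb F_{q^2}\setminus\mathbb F_q}(u_1\lambda^2+\lambda+u_2).$$
Then $f_1^2+f_1$ is the resultant of the form and its $q$-Frobenius transform, and $f_2$ is semi-invariant. As $\bar S$ is perfect, $f_1$ and $f_2$ are invariant. Their homogenizations have degrees $q+1$ and $q^2-q$, and have no common nontrivial zero on $\xi=0$. By (F2) and the base change $\xi=x^\delta$, we get $k[V]^S=k[x,f_1,f_2]$.

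In both situations each $p$-element of $\bar S$ fixes a divisor of $V/N$ pointwise. Since $N$ consists of transvections, (F1) gives $P=P_0$.

*Case 2: $W$ is a quotient, with coordinates $x,y$.* Case 1 for the dual representation gives $P=P_0$.

Suppose $N\ne1$. Then $N=P_a$, and $b$ is not identically zero because $W$ is irreducible. Average the invariant $Z$ of Proposition 3.2 over $S/P$. The result is an $S$-invariant congruent to $Z_0$ modulo $k[x,y]$. Thus $V/S=W/\bar S\times\mathbb A^1$.

Suppose $N=1$. Either $V$ splits over $S$, or $S=SL(2,q)$ with $q=2^s\ge4$ acts as the orthogonal group of $z^2+xy$. In the latter case apply (F2) to $z^2+xy$, to $x^qy+xy^q$, and to the product of the $q(q-1)/2$ rational lines that contain no $\mathbb F_q$-point of the conic. ∎

For irreducible groups we quote two classifications. In both, $q$ is a power of $p$.

**Theorem 3.4** (Mitchell [20], Hartley [10], Bloom [4]). *Let $G$ be irreducible and not monomial, of order divisible by $p$. Up to conjugacy, one of the following holds.*

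- (a) *$S=SL(3,q)$, or $p=2$ and $S=3.\mathfrak A_6$.*
- (b) *$S=SU(3,q)$ and $G\subset k^*GU(3,q)$.*
- (c) *$S=\Omega(3,q)$ with $q\ge5$ odd, or $p=5$ and $S=3.\mathfrak A_6$ or $3.\mathfrak A_7$.*
- (d) *$p=2$, $S=3^{1+2}\rtimes\mathbb Z/4$ and $G\subset k^*S$.*
- (e) *$p=3$, $S=\mathfrak A_5$ or $PSL(2,7)$, and $G\subset k^*S$.*

*In (a) we have $P=P_0$. In (c) and (e) there are no transvections.*

**Theorem 3.5** (Kemper and Malle [15]). *An irreducible reflection group $R\subset GL(3,k)$ has polynomial invariants, except possibly in two cases:*

- *$SU(3,q)\subset R\subsetneq GU(3,q)$;*
- *$q$ is odd, $\Omega(3,q)\subset R\subset O(3,q)$, and no mirror of $R$ contains a nonzero isotropic vector of $\mathbb F_q^3$.*

## §4. Crepant resolution of the quotients

We start with $p$-groups. If $P=P_0$, then $V/P$ is an affine space by §3.

**Proposition 4.1.** *Suppose $P\ne P_0$. Then $V/P$ is canonical exactly in types* (II), (III), (IV). *Its resolution from Proposition 2.4 then has Euler number $3$, $1+q/2$, $5$ respectively.*

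We use the notation of Proposition 3.2, and put $n=|E|$ and $u=\prod_E(Y+\alpha_g\xi)$. The form $dx\wedge dY\wedge dZ$ generates $\omega_{V/P}$.

**Claim I.** *Let $h(\xi,Y)$ be a form of degree $D=q+j$, with $j\ge1$, such that $w=\xi^jZ-h$ is invariant. If $V/P$ is canonical, then*
$$\frac{nq}{D}<1+\frac1d. \tag{$*$}$$

**Proof.** The function field of $V/P$ is $k(x,u,w)$. Up to a constant,
$$dx\wedge dY\wedge dZ=\xi^{-(n-1+j)}\,dx\wedge du\wedge dw.$$
Let $\nu$ be the monomial valuation in $x,u,w$ with weights $1/d,\ nj/D,\ j$. Its weights are rational, so it is divisorial.

For any extension of $\nu$, the definition of $u$ gives $\nu(Y)=j/D$. Hence $\nu(h)\ge j$ and $\nu(Z)\ge0$. So $\nu$ has a centre on $V/P$. Its log discrepancy is
$$\frac1d+\frac{nj}D+j-(n-1+j)=1+\frac1d-\frac{nq}D,$$
and this must be positive. ∎

To find $h$, set $\xi=1$ and write $\varphi$ as a coboundary. There are three cases.

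- **$n>q\ge2$.** Lemma 3.1(1) allows $D=n$, and $(*)$ fails.
- **$n>q=1$.** Since $E$ is abelian, $\varphi_g=\lambda\alpha_gY+\text{const}$ for a fixed $\lambda\ne0$. Then $p$ is odd, for otherwise $g^2\neq1$. Subtracting the coboundary of $\lambda Y^2/2$ leaves a homomorphism. So Lemma 3.1(2) allows $D=\max(2,n/p)$. Now $(*)$ forces $n=3$ and $d=1$, which is type (II).
- **$n\le q$.** Here $k[Y]_{\le q}=k[Y]_{<q}\oplus k\,u^{q/n}$ as $E$-modules. So Lemma 3.1 allows $D=q+n/p$. As $nq/D\ge np/(p+1)$, the inequality $(*)$ forces $n=2$. It then reads $d(q-1)<q+1$. Thus $d=1$ or $d=q=2$, which are types (III) and (IV).

**Claim II.** *In types* (II), (III), (IV), *Proposition 2.4 applies to $P$, with $r=2,\ q/2,\ 4$ respectively.*

**Proof.** In type (II), $P$ permutes suitable coordinates cyclically. In elementary symmetric functions, $V/P$ is the double cover
$$J^2=e_1^2e_2^2-e_2^3-e_1^3e_3 .$$
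Blow up the triple line $e_1=e_2=0$ of the branch divisor. The exceptional divisor and the strict transform meet transversally, along the smooth curve $e_2^3+e_1^3e_3=0$. Blowing up this curve completes a crepant resolution with two exceptional divisors, as in [27], [28].

In the other types, the decomposition of $k[Y]_{\le q}$ above and a rescaling bring the involution to the form
$$Y\mapsto Y+\xi,\qquad Z\mapsto Z+u^{q/2}.$$
The invariants $x$, $u$, $w=\xi Z+Yu^{q/2}$ and $t=Z^2+u^{q/2}Z$ satisfy
$$w^2+\xi u^{q/2}w+\xi^2t+u^{q+1}=0 .$$
This hypersurface is smooth off the $t$-axis. It is therefore normal and equal to $V/P$. The equation is modelled on Artin's for wild involutions of surfaces [1]. Canonical singularities of this kind are studied in [11], [12].

Work over $k(t)$. Blowing up a double point of a hypersurface of dimension two is crepant, by adjunction. The conic $w^2+tx^2=0$ is integral, and it is regular except at $w=x=0$.

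If $\xi=x$, the successive singular points have equations
$$w^2+tx^2+xu^{q/2}w+u^{2i+1}=0,\qquad i=q/2,\dots,1.$$
Each contributes one exceptional curve, and the equation with $i=0$ is regular.

If $\xi=x^2$ and $q=2$, the first blow-up contributes one curve and leaves one singular point. The successive singular points are then
$$w^2+tx^2+xu^i+x^2u^{4-i}w=0,\qquad i=3,2,1.$$
Each contributes one curve, and the last tangent conic is smooth. ∎

This proves Proposition 4.1.

**Proposition 4.2.** *If $G$ is reducible and satisfies condition* (4), *then $X$ is resolvable.*

**Proof.** By Proposition 3.3 and Corollary 2.2(1), we may assume that $G$ preserves a line $L=\{x=y=0\}$. The kernel of $G\to GL(V/L)$ has the form $K=N\rtimes\mu_e$, where $N$ consists of transvections and $\mu_e$ scales $z$.

Suppose $e>1$. Then $k[V]^K=k[x,y,Z_0^e]$ with $Z_0=\prod_{g\in N}gz$. The zero set of $Z_0$ is the union of the mirrors of the homologies in $K$, so it is $G$-stable. Hence $G/K$ acts linearly on $x,y,Z_0^e$, and faithfully on $x,y$. Replacing $G$ by $G/K$, we may assume $e=1$.

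Now every reflection lies in the pointwise stabilizer $H$ of $L$, which is normal of index prime to $p$. Apply Proposition 2.4 and Corollary 2.2(2). ∎

**Proposition 4.3.** *If $G$ is monomial and transitive on the coordinate axes, and $K_X$ is Cartier, then $X$ is resolvable.*

**Proof.** Replacing the coordinates by a common power, we may assume that no reflection is diagonal. If reflections remain, they generate a conjugate of the group $G(m,m,3)$. Its index is prime to $p$. Its invariants are generated by $xyz$ and the first two elementary symmetric functions of $x^m,y^m,z^m$. So Corollary 2.2(1) applies.

Otherwise $G\subset SL(3,k)$ has no reflections. Involutions are reflections when $p=2$, so only $p=3$ needs attention. Here we follow the construction of Ito [13] and Yamamoto [27].

Let $G'$ be the diagonal subgroup. We may assume that $G$ contains the cyclic permutation $T$. The toric resolution $Y=G'\text{-Hilb}(V)$ corresponds to a $T$-invariant triangulation of a triangle. Since $3\nmid|G'|$, the barycentre is not a lattice point, so it is interior to one small triangle. All fixed points of $T$ lie in the corresponding chart $\mathbb A^3$, where $T$ permutes the coordinates.

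By Proposition 4.1, blowing up singular loci resolves $Y/\langle T\rangle$ crepantly. The group $G/\langle G',T\rangle$ has order at most two and acts on this resolution. Theorem 2.1 finishes the proof. ∎

**Proposition 4.4.** *Let $p=3$, and let $S\subset SL(3,k)$ be $\mathfrak A_5$ or $PSL(2,7)$. Then $V/S$ is resolvable.*

As Markushevich [19] and Roan [22] did over $\mathbb C$, we blow up an explicit hypersurface. The equations and the centres are different in characteristic three.

By Theorem 3.5, the reflection group $\pm S$ has invariant ring $k[A,B,C]$. The degrees are even, their product is $2|S|$, and their sum exceeds the number of mirrors, $15$ or $21$, by three. So they are $(2,6,10)$ or $(4,6,14)$. The variety $V/S$ is the double cover $J^2=\Delta(A,B,C)$, where $J$ is the product of the mirrors. The polynomial $\Delta$ is irreducible.

**Claim III.** *In suitable generators, with $N=B^2-A^3$ and a constant $\alpha$,*
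$$\Delta=C^3+\alpha A^2BC^2+A^3(B^2+AC)^2\qquad(S=\mathfrak A_5),$$
$$\Delta=C^3+A^2BC^2-A^4NC+A^3BN^2\qquad(S=PSL(2,7)).$$

**Proof.** Let $v\neq0$. If $S_v$ has order prime to $3$, it embeds in $SL(2,k)$, and such subgroups of $S$ are cyclic. Otherwise $S_v$ is triangular by Proposition 3.3. Its diagonal entries then have the form $(\tau,1,\tau^{-1})$, so fixing $v$ forces $|S_v|=3$.

The nontrivial stabilizers therefore have order $m=2,3,5$ for $\mathfrak A_5$ and $m=3,4$ for $PSL(2,7)$, with one conjugacy class for each $m$. Each normalizer is dihedral of order $2m$ and acts on $kv$ by $\pm1$. The singular curves of $\Delta=0$ are the images of these lines.

For $m\ne3$, the transversal singularity is $y^2=x^m$, by (F1). For $m=3$, the stabilizer in $\pm S$ is $\mathfrak S_3$ in its permutation representation, so $\Delta$ has multiplicity three along the curve.

A cyclic invariant of degree prime to $3$ vanishes at $(1,1,1)$. So this triple curve is $A=C=0$, and $\Delta\in(A,C)^3$. The $C$-axis is fixed by scalars of order $5$ or $7$, so it is not a singular curve. Hence $C^3$ occurs in $\Delta$, and $A$ is not identically zero on the other singular curves.

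*The group $\mathfrak A_5$.* In the slice $A=1$, move the point with $m=5$ to $B=C=0$. Its tangent has contact at least four, so it is not $B=0$. We may take it to be $C=0$. Give $B,C$ the weights $1,2$. The lowest part of $\Delta$ is then $(\lambda B^2+\mu C)^2$ with $\mu\ne0$. The only possible higher monomials are $BC^2$ and $C^3$. Irreducibility gives $\lambda\ne0$, and we rescale.

*The group $PSL(2,7)$.* If $B$ vanished on the curve with $m=4$, then so would $C$, because $\Delta|_{B=0}=C^3+\gamma A^7C$. But the $A$-axis is fixed by a scalar of order four, so it is not a singular curve. After adding a multiple of $A^2B$ to $C$ and rescaling, the curve is thus $C=N=0$, and
$$\Delta=C^3+\alpha A^2BC^2+2\beta A^4NC+A^3BN^2 .$$
For $A=1$ and $C=By$, we get $\Delta/B=(1+N)(y^3+\alpha y^2)+2\beta Ny+N^2$. A tacnode requires $\alpha=\beta^2$ and $\beta^3=1$. So $\alpha=\beta=1$. ∎

We now blow up the base $\mathbb A^3$. Along a smooth curve of multiplicity two or three, we divide the branch equation by the square of the exceptional equation. At a point of multiplicity four, we divide by its fourth power. Both operations are crepant for the double cover, and it suffices to reach a smooth branch divisor.

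In each chart we examine only points not covered by the other charts. The branch divisor is smooth along a coordinate plane if its restriction to that plane is smooth. Each noncompact centre below is a $\mathbb G_m$-orbit, not lying over the origin, together with its limit point. It is therefore closed.

We shall also use the following observation. The cone over an irreducible singular plane cubic has an equation $z\,f_2(x,y)+f_3(x,y)$ with $f_2,f_3$ coprime. So blowing up its singular line makes it smooth.

**Claim IV.** *$V/\mathfrak A_5$ is resolvable.*

**Proof.**

1. Blow up $B=C=0$. In the chart $B=Cb$, the restriction to $b=0$ is $C+A^5$. The chart $C=Bc$ gives
$$Bc^3+\alpha A^2Bc^2+A^3(B+Ac)^2 .$$
2. Blow up $B=c=0$. The charts $B=c\beta$ and $c=B\gamma$ give
$$c^2\beta+\alpha A^2c\beta+A^3(\beta+A)^2,\qquad B^2\gamma^3+\alpha A^2B\gamma^2+A^3(1+A\gamma)^2 .$$
3. Blow up the projective line $\{A=c=0\}\cup\{A=B=0\}$. In the chart $A=ca$, the restriction to $a=0$ is $\beta$. In the chart $B=Ab$, the restriction to $\gamma=0$ is $A$. The charts $c=Ae$ and $A=Ba$ give
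$$F=e^2\beta+\alpha Ae\beta+A(\beta+A)^2,\qquad \gamma^3+\alpha Ba^2\gamma^2+Ba^3(1+Ba\gamma)^2 .$$
In the last chart only the line $a=\gamma=0$ remains to be examined.
4. Blow up this triple line. The exceptional divisor and the strict transform meet transversally along $\gamma^3+Ba^3=0$, which is an affine line.
5. Blow up that affine line.
6. The cubic $F$ is irreducible: its coefficients in $e$ are coprime, and its discriminant in $e$ has $A$ as a simple factor. It is singular, because the curve with $m=2$ has not been blown up. Blow up the singular line of the cone $F=0$. ∎

**Claim V.** *$V/PSL(2,7)$ is resolvable.*

**Proof.**

1. Blow up $A=C=0$. In the chart $A=Ca$, the restriction to $a=0$ is $C$. The chart $C=Ac$ gives
$$A\,(c^3+ABc^2-A^2Nc+BN^2).$$
2. Blow up the origin, which has multiplicity four. In the chart $A=ca$, $B=cb$, the divisor is smooth along $a=b=0$. The charts $(B,c)=(Ab,Ah)$ and $(A,c)=(Ba,Bg)$ give
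$$h^3+Abh^2-A^2nh+A^2bn^2,\qquad a\,(g^3+Bag^2-B^2a^2mg+B^2m^2),$$
where $n=b^2-A$ and $m=1-Ba^3$. In the second of these only the plane $a=0$ is new.
3. Blow up the projective line $\{A=h=0\}\cup\{B=g=0\}$. In the chart $A=ha'$, the restriction to $a'=0$ is $h$. The chart $h=Ae$, with coordinates $b,n,e$, gives
$$(b^2-n)(e^3+be^2-ne)+bn^2 .$$
4. Over $a=0$, the two components now meet transversally along the strict transform of the cusp $g^3+B^2=0$. Blow up this affine line.
5. Blow up $e=n=0$. In the chart $e=n\varepsilon$, the restriction to $\varepsilon=0$ is $b$. The chart $n=e(\mu-b)$ gives the cubic cone
$$b(e^2+\mu^2)+e\mu(\mu-e).$$
6. Blow up its singular line $e=\mu=0$. ∎

This proves Proposition 4.4.

**Proposition 4.5.** *Let $G$ be as in Theorem 3.4, with $K_X$ Cartier. In cases* (a), (d), (e), *$X$ is resolvable. In cases* (b), (c), *condition* (4) *implies that $G$ contains a homology and that $X$ is resolvable.*

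**Proof.** (a) Apply Theorem 3.5 and Corollary 2.2(1) to $S$.

(b) Take the Hermitian form $w=z^qx+zx^q-y^{q+1}$. The group $P$ is given by $a\in\mathbb F_{q^2}$, $b=a^q$ and $c^q+c=a^{q+1}$. In the notation of Claim I,
$$d=1,\qquad n=q^2,\qquad Z=z^q+zx^{q-1},\qquad D=q+1 .$$
Let $v\neq 0$ be fixed by $P$. The diagonal homologies in $G_v$ scale $y$ only, and form a group $\mu_e$ with $e\mid q+1$. The subgroup $P\mu_e$ is normal in $G_v$, has index prime to $p$, and contains all its reflections. By Proposition 2.4 and Corollary 2.2(3), $V/P\mu_e$ is canonical.

Its canonical sheaf is generated by $x^{-n}dx\wedge d(u^e)\wedge dw$. Indeed, $x,u^e,w$ are coordinates where $x\ne0$, and the covering by $V/P_0$ is generically étale along $x=0$. The valuation of Claim I now has log discrepancy
$$2-q^2\Bigl(1-\frac e{q+1}\Bigr).$$
This is positive only for $e=q+1$. Then $G$ contains $GU(3,q)$ as a normal subgroup of index prime to $p$. Theorem 3.5 and Corollary 2.2(1) apply.

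(c) Let $v\neq 0$ be fixed by $P$. We have $P_0=1$ and $|P|\ge5$. By Proposition 3.3, $G_v$ is triangular, so $P$ is normal in it. If $G_v$ had no reflection, then $V/P$ would be canonical by Proposition 2.4 and Corollary 2.2(3). This contradicts Proposition 4.1.

So the mirror of some homology contains $v$. The nonscalar normal subgroup $R$ contains the irreducible quasisimple group $S$. In the orthogonal case $v$ spans a rational isotropic line. Thus $R$ is not an exception in Theorem 3.5, and Corollary 2.2(1) applies.

(d) The reflections of $S$ generate $G(3,3,3)$, which has index two and degrees $3,3,6$. The remaining involution fixes no divisor of the quotient. In suitable generators it is therefore
$$(\xi,Y,Z)\mapsto\bigl(\xi,\ Y+\xi,\ Z+\beta(Y^2+\xi Y)+\gamma\xi^2\bigr),\qquad\beta\ne0 .$$
Adding $\gamma\xi Y$ to $Z$ and rescaling gives the involution of Claim II with $d=1$ and $q=2$. So $V/S$ has a $\mathbb G_m$-equivariant projective crepant resolution, of Euler number $2$.

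The group $G$ is generated by $S$ and scalars. Nontrivial elements of $G/S$ fix no divisor of $V/S$, since they act through a grading with weights $1,1,2$. Apply Corollary 2.2(2).

(e) If $-1\in G$, apply Corollary 2.2(1) to $\pm S$. Otherwise $G$ has no reflection, so $G\subset SL(3,k)$ and $G=S$. This is Proposition 4.4. ∎

**Proof of Theorem 1.1(A).** The implications (1)⇒(2) and (3)⇒(4) are clear, and (2)⇒(3) is Proposition 2.3. Assume (4). If $|G|$ is invertible in $k$, use Corollary 2.2(1). Otherwise $G$ is reducible, or irreducible and monomial, or listed in Theorem 3.4. These cases are Propositions 4.2, 4.3 and 4.5. ∎

## §5. Euler numbers and conjugacy classes

**Lemma 5.1.** *The resolutions of Claims IV and V have Euler numbers $8$ and $9$.*

**Proof.** Let $\widetilde X\to M$ be the double cover of the last blow-up of $\mathbb A^3$. The scalar $-1\in\mathbb G_m$ acts as the covering involution. So the $\mathbb G_m$-fixed loci of $\widetilde X$ and $M$ are in bijection, and $\chi(\widetilde X)=\chi(M)$.

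Blowing up an affine line adds $1$ to the Euler number. Blowing up a projective line or a point adds $2$. The two sequences give
$$1+(1+1+2+1+1+1)=8,\qquad 1+(1+2+2+1+1+1)=9.\qquad∎$$

**Theorem 5.2.** *Part* (B) *of Theorem 1.1 holds.*

**Proof.** By (A) we may assume that $K_X$ is Cartier. If $P=1$, use Theorem 2.1. Otherwise note that $G$ has no homologies.

*Case 1: $P=P_0$.* Then $R=S$, and $k[V]^S$ is polynomial. For reducible $G$ this was shown in §3. For irreducible $G$, either $p=2$ and $S=G(m,m,3)$, or we are in Theorem 3.4(a). By Corollary 2.2(1), $X$ is resolvable and $\chi(\widetilde X)=\kappa$.

*Case 2: $P\ne P_0$.* By Proposition 3.3, $G$ is triangular or irreducible.

If $G$ is triangular, then $P$ is normal and contains $R$. By Corollary 2.2 and Proposition 4.1, $X$ is resolvable exactly in types (II), (III), (IV).

If $G$ is irreducible, use Propositions 4.3 and 4.5. The monomial groups and case (e) are resolvable, and have type (II). Case (d) is resolvable, and has $P=\mathbb Z/4$, of type (III) with $q=2$. Cases (b) and (c) are not resolvable, and have $[P:P_0]\ge4$. This proves the criterion, and it remains to compute $\chi$.

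*Type (II).* The groups $\mathfrak A_5$ and $PSL(2,7)$ have $5$ and $6$ conjugacy classes, and their elements of order three are conjugate to their inverses. So Lemma 5.1 gives $\kappa+3$.

A triangular group of this type is $\mathbb Z/3$ or $\mathfrak S_3$. In a monomial group, the normalizer of $P$ is a complement to the diagonal subgroup $G'$, because $P$ centralizes no nontrivial element of $G'$. So every remaining group is $G'\rtimes\mathbb Z/3$ or $G'\rtimes\mathfrak S_3$, with $G'$ abelian of order prime to $3$. For such subgroups of $SL(3,k)$ without reflections, Yamamoto's main theorem [27] gives $\kappa$ and $\kappa+3$ respectively.

*Types (III) and (IV).* In case (d) we have $G=S$ and $\chi(\widetilde X)=2=\kappa$, as required.

Let $G=P\rtimes T$ be triangular, with $T$ diagonal, and take $\mathrm{diag}(\tau_1,\tau_2,\tau_3)\in T$. The groups $a(P_0)\subset a(P)$ are vector spaces over $\mathbb F_2(\tau_1/\tau_2)$, and the index is two. Hence $\tau_1=\tau_2$. The same argument with $b$ gives $\tau_2=\tau_3$. So $T$ is scalar, of order $1$ or $3$, and $\kappa=2|T|$. In type (IV) the form $dx\wedge dY\wedge dZ$ has degree $7$, so $T=1$.

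Let $Y'$ be the resolution of $V/P$ from Proposition 4.1. If $T=1$, then $\widetilde X=Y'$. Suppose $|T|=3$. The resolution of $Y'/T$ replaces each isolated fixed point by $\mathbb P^2$. It replaces each fixed curve by two $\mathbb P^1$-bundles meeting in a section. Since $T\subset\mathbb G_m$, the locus $Y'^{\,T}$ contains all $\mathbb G_m$-fixed points. So by (F3),
$$\chi(\widetilde X)=3\,\chi(Y'^{\,T})=3\,\chi(Y').$$
In every case $\chi(\widetilde X)=\frac\kappa2\,\chi(Y')$, and Proposition 4.1 gives the table. ∎

This completes the proof of the Main Theorem.

**Example 5.3.** Let $p=2$, and use the parameters $(a,b,c)$ of §3.

- For $q=2^s\ge2$, the group $\{a=b\in\mathbb F_2,\ c\in\mathbb F_q\}$ has type (III). Its quotient has $\chi(\widetilde X)=1+q/2$, although $G/R=\mathbb Z/2$ for every $q$.
- The group $\{a,c\in\mathbb F_4,\ b=a+a^2\}$ of order $16$ has type (IV). After adjoining the scalars $\mu_3$, the divisor $K_X$ is no longer Cartier. So that condition cannot be omitted from (B).

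**Remark 5.4.** Part (A) does not extend to dimension four. For $p\ne2$, the quotient $\mathbb A^4/\pm1$ is Gorenstein and terminal but has no crepant resolution.

Nor does it extend to finite subgroup schemes of $SL(3)$. Let $p$ be odd, put $Q=xy+z^2$, and take the Frobenius kernel of $SO(Q)$. Its invariant ring is $k[x^p,y^p,z^p,Q]$, since this ring is normal and has the correct fraction field. The quotient is the hypersurface $uv+w^2=Q^p$. Successive point blow-ups show that it is terminal. It is factorial because $w^2-Q^p$ is irreducible. Hence it has no crepant resolution.
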